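\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{quest}{Question}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\CF}{\widehat{CF}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{Tight contact structures from ground states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every Heegaard diagram of a rational homology sphere contains a contact invariant. Give the regions of the diagram positive areas, and call a generator a ground state if it has strictly least action for some such choice. Every ground state represents the Ozsv\'ath--Szab\'o invariant of a contact structure, and the invariant of every contact structure is represented by a ground state. As an application, every strong L-space, and more generally every rational homology sphere with a Heegaard diagram whose Floer differential vanishes, is tight with both of its orientations.
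\end{abstract}

\section{Introduction}

Contact structures on a closed oriented three-manifold (always positive and co-oriented here) are either {\it overtwisted} or {\it tight}. Overtwisted ones exist on every manifold and are classified by homotopy theory \cite{yasha}. Tight ones need not exist: the Poincar\'e sphere has none for one of its two orientations \cite{notight}.

Giroux's correspondence \cite{giroux} turns the distinction into a question about open books. Goodman \cite{goodman} proved that an open book is overtwisted exactly when it is stably equivalent to one with a sobering arc, and Honda, Kazez and Mati\'c \cite{rv} gave a similar criterion using arcs that veer left. These are certificates of overtwistedness. The usual certificate of tightness is the non-vanishing of the invariant $c(\xi)\in \HF(-M)$ of Ozsv\'ath and Szab\'o \cite{oscontact}. In a Heegaard diagram built from an open book, this invariant is a single generator \cite{hkmclass}.

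Which manifolds have such a certificate? An irreducible manifold is tight if $b_1>0$ \cite{gabai1,confol} or if it is toroidal \cite{colin,hkmconvex}, and the Seifert case is settled by Lisca and Stipsicz \cite{ls}. This leaves hyperbolic rational homology spheres, for which results are known in families. For instance Li, Wan and Zhou \cite{lwz} treat all negative surgeries on knots in $S^3$. A difficulty is that a manifold does not usually come with a promising open book. It does come with Heegaard diagrams, and in this paper we find contact invariants in all of them.

In a pointed Heegaard diagram of a rational homology sphere, two generators $\y,\x$ are joined by a unique rational domain $D(\y,\x)$ with multiplicity zero at the basepoint.

\begin{defn}\label{ground}
A generator $\x$ is a {\it ground state} if the regions of the diagram can be given positive areas so that $D(\y,\x)$ has positive signed area for every generator $\y\neq \x$.
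\end{defn}

Every diagram has ground states, and the condition is a finite system of linear inequalities. Our main result is:

\begin{thm}\label{main}
Let $M$ be a rational homology sphere.
\begin{enumerate}
\item A ground state of any pointed Heegaard diagram of $-M$ is a cycle representing $c(\xi)$ for some contact structure $\xi$ on $M$.
\item For every contact structure $\xi$ on $M$, the class $c(\xi)$ is represented by a ground state of some pointed Heegaard diagram of $-M$.
\end{enumerate}
\end{thm}

So a ground state which is not a boundary proves that $M$ is tight, and every non-zero contact invariant can be found this way. No hypothesis of irreducibility, fiberedness or tautness is made. A rational homology sphere is a {\it strong L-space} \cite{ll,gl} if it has a diagram with exactly $|H_1(M)|$ generators. These manifolds have no co-oriented taut foliations, so the method of \cite{confol} does not apply to them.

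\begin{cor}\label{strongintro}
Every strong L-space carries a tight contact structure with each of its orientations.
\end{cor}

The problem behind this work is whether every hyperbolic three-manifold is tight. We do not solve it. Theorem \ref{main} removes the contact geometry from its Floer-theoretic version, but we cannot show that a general hyperbolic manifold has a ground state which survives in homology.

The closest earlier results are these. For a fibered knot, the lowest class in the knot filtration maps to the contact invariant. This is the definition in \cite{oscontact}, and Hedden and Plamenevskaya \cite{hp} extended it to rationally fibered knots. Proposition \ref{lowest} below is a version for weighted graphs which need not be fibered. Its proof rests on the work of Gabai, Juh\'asz, Honda--Kazez--Mati\'c and Juh\'asz--Zemke recalled in the next section. In a related spirit, Ishii, Ishikawa, Koda and Naoe \cite{flowspine} attach contact structures to positive flow-spines.

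Section \ref{background} collects background. In section \ref{states} we prove the first half of Theorem \ref{main}, and in section \ref{special} we look at open book diagrams and prove the second half. Section \ref{criterion} states the resulting criterion, and section \ref{strong} applies it.

\section{Background}\label{background}

\subsection{Conventions}

Manifolds and surfaces are compact and oriented. Floer homology has coefficients in $\zz/2$. Throughout, $M$ is a rational homology sphere and $N=-M$. Floer homology is computed on $N$ and its submanifolds, while contact structures live on $M$ and its submanifolds.

\subsection{Heegaard diagrams}

Let $(\Sigma,\alpha,\beta,z)$ be a pointed Heegaard diagram of $N$ of genus $g$, with chain complex $\CF$ \cite{osdisks}. The {\it regions} are the components of $\Sigma\setminus(\alpha\cup\beta)$. The four quadrants at a point $p\in\alpha\cap\beta$ form two opposite pairs, which we call {\it outgoing} and {\it incoming}. They are named so that a {\it rational domain} from $\x$ to $\y$ is a rational combination $D$ of regions with
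\begin{equation}\label{corner}
\mathrm{out}_p(D)-\mathrm{in}_p(D)=[p\in\x]-[p\in\y]\qquad\text{for all }p.
\end{equation}
Here $\mathrm{out}_p$ and $\mathrm{in}_p$ are the sums of the multiplicities over the two pairs, and a bracket is $1$ or $0$ as its statement is true or false.

The curves of $\alpha\cup\beta$ form a basis of $H_1(\Sigma;\qq)$. Hence there is exactly one rational domain $D(\x,\y)$ from $\x$ to $\y$ with $n_z=0$, and these domains add under composition. If $\y$ appears in $\partial\x$, then $D(\x,\y)$ is integral and non-negative.

Choose further points $w_1,\dots,w_n$ off the curves, with $n\geq 1$, and positive rational weights $a_1,\dots,a_n$. Put $\area(D)=\sum_j a_j\,n_{w_j}(D)$. The {\it action} is the function $A$ on generators, unique up to a constant, with
\[ A(\x)-A(\y)=\area D(\x,\y). \]
The generators of action at most $a$ span a subcomplex $\CF_{\leq a}$.

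\subsection{Sutured manifolds}

Removing small disks around $z,w_1,\dots,w_n$ gives a diagram of a balanced sutured manifold $(Y,\gamma)$ \cite{juhasz1}. It is the exterior in $N$ of a graph with two vertices and $n+1$ edges. Its sutures are the meridians $\mu_0,\mu_1,\dots,\mu_n$ of these edges, with $\mu_0$ around $z$, and the surfaces $R_\pm(\gamma)$ are connected and planar.

We have $H_2(Y)=0$, and $H_1(Y;\qq)$ has basis $\mu_1,\dots,\mu_n$, with $\mu_0=-\sum_{j\geq1}\mu_j$. Define $\psi\in H^1(Y;\qq)$ by $\psi(\mu_j)=a_j$ for $j\geq 1$. The relative $\mathrm{Spin}^c$ structures of $\x$ and $\y$ on $Y$ differ, rationally and up to a universal sign, by $\sum_j n_{w_j}(D(\x,\y))\mu_j$. So the action is an affine function of the relative $\mathrm{Spin}^c$ structure, with linear part $\pm\psi$.

The associated graded complex of the action filtration computes $SFH(Y,\gamma)$. Since $\HF(N)\neq0$, it follows that $SFH(Y,\gamma)\neq 0$.

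Any two diagrams of $(Y,\gamma)$ are related by Heegaard moves \cite{juhasz1}. Capping the boundary circles turns these into moves of closed diagrams which avoid all the basepoints. As for the knot filtration \cite{osknots}, such moves induce filtered chain homotopy equivalences of $\CF$. Thus the groups $H_*(\CF_{\leq a})$ and their maps to $\HF(N)$ can be computed from any diagram of $(Y,\gamma)$.

We need two facts about tautness.

\begin{thm}[Juh\'asz \cite{juhasz1}]\label{taut}
An irreducible balanced sutured manifold with $SFH\neq0$ is taut.
\end{thm}

\begin{thm}[Gabai {\cite[Lemma 0.7]{gabai2}}]\label{groomed}
Every non-zero class in $H_2(Y,\partial Y)$ of a taut sutured manifold is represented by a groomed surface $S$ whose decomposition is taut.
\end{thm}

We use only one consequence of being groomed. If $\partial S$ meets the boundary of a component $V$ of $R(\gamma)$, then $S\cap V$ consists of arcs, and all intersections of $\partial S$ with any one component of $\partial V$ have the same sign. Recall also that a decomposition with a taut result can only start from a taut sutured manifold, provided each component has a suture \cite{gabai1,gabai2}.

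\subsection{Contact invariants}

A contact structure $\xi$ on $(-Y,-\gamma)$, with convex boundary, has an invariant $EH(\xi)\in SFH(Y,\gamma)$ \cite{hkmsutured}. If $Y$ is $N$ minus a ball, with one suture, then $\xi$ extends over the ball in the standard way and $EH(\xi)$ is the class $c$ of the extension. The class $c$ vanishes for overtwisted structures.

\begin{thm}[Honda--Kazez--Mati\'c \cite{hkmsutured}]\label{nonzero}
A taut balanced sutured manifold carries a contact structure with $EH\neq0$.
\end{thm}

The gluing maps of \cite{hkmtqft} preserve $EH$. Juh\'asz and Zemke computed these maps for contact handles, which gives the following.

\begin{thm}[Juh\'asz--Zemke \cite{jz}]\label{handles}
Let $(\Sigma,\alpha,\beta)$ be an admissible sutured diagram and let $u$ be a cycle representing $EH(\xi)$.
\begin{enumerate}
\item Attaching a band to $\partial\Sigma$ gives a diagram for the attachment of a contact $1$-handle. The complex is unchanged, and $u$ represents the invariant of the new contact structure.
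\item Let $\lambda_\alpha,\lambda_\beta\subset\Sigma$ be proper arcs with the same endpoints, disjoint from $\alpha$ and from $\beta$ respectively. Attach a band at the endpoints and close the arcs up over it to new curves $\alpha_0,\beta_0$. Do this so that they meet in the band at a single point $c$, whose outgoing quadrants touch the two free sides of the band. The result is a diagram for the attachment of a contact $2$-handle along the curve made of $\lambda_\alpha\subset R_-$ and $\lambda_\beta\subset R_+$. The map $\y\mapsto\y\cup c$ is a chain map, and $u\cup c$ represents the invariant of the new contact structure.
\end{enumerate}
In both cases the new diagram is admissible.
\end{thm}

\section{Ground states}\label{states}

Put one weighted point in each region. Then Definition \ref{ground} says that $\x$ is the unique generator of least action. The condition is open, so the weights may be taken rational. Since $D(\x,\y)\neq0$ for $\x\neq\y$, generic weights give all generators different actions, so every diagram has a ground state. The definition can also be put without weights:

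\begin{lem}\label{gordan}
A generator $\x$ is a ground state if and only if no convex combination of the domains $D(\x,\y)$, $\y\neq\x$, is non-negative.
\end{lem}
\begin{proof}
Work in the vector space whose basis is the set of regions not containing $z$. By Gordan's alternative, exactly one of two things happens. Either some linear functional is positive on all basis vectors and all $D(\y,\x)$, or a non-trivial non-negative combination of these vectors is zero. The first case says that $\x$ is a ground state. In the second the combination must involve some $D(\y,\x)=-D(\x,\y)$, and after rescaling it says that a convex combination of the $D(\x,\y)$ is non-negative.
\end{proof}

\begin{thm}\label{forward}
A ground state of a diagram of $-M$ is a cycle representing $c(\xi)$ for some contact structure $\xi$ on $M$.
\end{thm}

The plan is to cut $Y$ along a surface dual to $\psi$ and then glue it back in a particular way. The resulting diagram will be assembled from contact handles even after the sutures $\mu_1,\dots,\mu_n$ are capped off, and its contact class will have least action. To begin, we need $Y$ to be taut. The next lemma is a leading term argument of the kind used by Brown \cite{brown}.

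\begin{lem}\label{irreducible}
If there is a unique generator $\x$ of least action, then $Y$ is irreducible.
\end{lem}
\begin{proof}
Let $G=\pi_1(Y)$, let $\tilde Y$ be the universal cover, and let $\tilde R$ be the preimage of $R_-$. We build $Y$ from $R_-\times I$ with a $1$-handle for each $\alpha_i$ and a $2$-handle for each $\beta_j$. So $H_2(\tilde Y,\tilde R)$ is the kernel of a map of free $\zz G$-modules
\[ d(e_j)=\sum_i\ \sum_{p\in\alpha_i\cap\beta_j}\pm\, g_p f_i,\qquad g_p\in G. \]
The classes $\sum_{p\in\y}[g_p]\in H_1(Y)$ record the relative $\mathrm{Spin}^c$ structures of the generators, up to a translation and a universal sign \cite{fjr}. Hence, for one choice $\psi'=\pm\psi$, the function $h(p)=\psi'(g_p)$ satisfies $\sum_{p\in\y}h(p)=A(\y)+\mathrm{const}$.

Generators are the perfect matchings of the bipartite graph whose vertices are the curves and whose edges are the intersection points. The matching $\x$ has strictly least $h$-weight. It still has least weight if $h$ is lowered by a small $\delta>0$ on every edge outside $\x$. Apply duality for the assignment problem to these lowered weights. We get numbers $u_i,v_j$ with
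\[ h(p)+u_i-v_j\geq0\qquad\text{for }p\in\alpha_i\cap\beta_j, \]
and with equality exactly when $p\in\x$.

Number the curves so that $\x=(x_1,\dots,x_g)$ with $x_j\in\alpha_j\cap\beta_j$. For $k\in G$, give $ke_j$ the height $\psi'(k)+v_j$ and $kf_i$ the height $\psi'(k)+u_i$. Then $d(ke_j)$ is $\pm kg_{x_j}f_j$, which has the same height as $ke_j$, plus terms of greater height. Different $ke_j$ have different leading terms. The lowest terms of a non-zero chain therefore cannot cancel under $d$, and $d$ is injective.

So $H_2(\tilde Y,\tilde R)=0$. Also $H_2(\tilde R)=0$, because $R_-$ has boundary. Thus $\pi_2(Y)=H_2(\tilde Y)=0$. Every embedded sphere then bounds a homotopy ball, which is a ball by the Poincar\'e conjecture \cite{mt}.
\end{proof}

Next we describe the regluing. Suppose that $(Y,\gamma)$ decomposes along $S$ to a balanced $(Y',\gamma')$, and assume:
\begin{itemize}
\item[($*$)] every component of $\partial S$ crosses the sutures, and every component of $S$ crosses them at least four times.
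\end{itemize}
Then $\partial S$ consists of arcs $\partial_\pm S$ in $R_\pm(\gamma)$, separated by short {\it edges} crossing the annuli $\gamma$. Call an edge {\it rising} if the oriented curve $\partial S$ runs along it from $R_-$ to $R_+$, and {\it falling} otherwise.

There is an orientation preserving simple branched covering
\[ \pi:S\to[0,1]\times[0,1] \]
which takes $\partial_-S$ to the bottom of the square, $\partial_+S$ to the top, and the rising and falling edges to the two vertical sides. To see this, take a component of genus $h$ whose $b$ boundary circles have $m_1,\dots,m_b$ rising edges. Then $m=\sum m_i\geq2$ by ($*$). A permutation of cycle type $(m_1,\dots,m_b)$ is a product of $m+b-2$ transpositions acting transitively. Appending $h$ pairs of equal transpositions gives the monodromy of a cover with the required genus and boundary.

Let $c_1,\dots,c_q\in S$ be the branch points, placed over distinct horizontal positions $t_1,\dots,t_q$. The vertical segment from $\pi(c_i)$ to the top of the square has two lifts starting at $c_i$, and together they form a proper arc $\sigma_i\subset S$. The segment to the bottom gives an arc $\tau_i$ in the same way. The arcs $\sigma_i$ and $\tau_i$ cross once, at $c_i$, and there are no other intersections among these arcs. Two opposite quadrants at $c_i$ lie over the left of $\pi(c_i)$ and two lie over the right.

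Let $S_\pm\subset R_\pm(\gamma')$ be the two copies of $S$ in $\partial Y'$. The suture $\gamma'$ runs along $S_+$ in the copy of $\partial_-S$, and along $S_-$ in the copy of $\partial_+S$. Take an admissible diagram $(\Sigma',\alpha',\beta')$ of $Y'$ and glue $S$ to $\partial\Sigma'$ along these copies of $\partial_-S$ and $\partial_+S$. Call the result $\Sigma_S$.

The arcs $\sigma_i\subset S_-$ are disjoint proper arcs in $R_-(\gamma')$, which is $\Sigma'$ compressed along $\alpha'$. They can therefore be drawn as disjoint arcs in $\Sigma'\setminus\alpha'$. Joining them to the arcs $\sigma_i\subset S$ gives $q$ new $\alpha$-curves in $\Sigma_S$. In the same way the arcs $\tau_i\subset S_+$ give $q$ new $\beta$-curves. The construction is akin to the surface diagrams of Juh\'asz \cite{juhasz2} and the gluing of Zarev \cite{zarev}. The purpose of the branched covering is to put the handles in a linear order.

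The local picture is the same at every $c_i$, so the outgoing quadrants always lie over the same side of the square. Reflect the square if necessary so that {\it the outgoing quadrants are on the right}. The edges over the left side are then either the rising ones or the falling ones. Which it is depends only on orientation conventions, and not on $S$.

\begin{lem}\label{reglue}
The surface $\Sigma_S$ with these curves is a diagram of $(Y,\gamma)$. It is obtained from $(\Sigma',\alpha',\beta')$ by attaching a thin strip along each left edge, as in Theorem \ref{handles}(1), followed by $q$ moves as in Theorem \ref{handles}(2), whose distinguished points are $c_1,\dots,c_q$.
\end{lem}
\begin{proof}
Let $S^t=\pi^{-1}([0,t]\times[0,1])$, and let $Y_t$ be obtained from $Y'$ by attaching $S^t\times I$ along the copies of $S^t$ in $S_+$ and $S_-$. Extend $R_\pm$ over $(\partial_\pm S\cap S^t)\times I$. Each vertical edge of $S^t$ gives a rectangular face of $S^t\times I$. Let the suture cross this face diagonally, from its bottom corner on $S_+$ to its top corner on $S_-$. Then $Y_1=(Y,\gamma)$. We claim that $\Sigma'\cup S^t$, with the old curves and those new ones for which $t_i<t$, is a diagram of $Y_t$.

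For small $t$, the surface $S^t$ is a union of strips. Each strip meets $\gamma'$ once on $S_+$ and once on $S_-$, so its product with $I$ is a $1$-handle attached at two points of the suture. This is the first move.

When $t$ passes $t_i$, the surface $S^t$ gains a band joining two of its right edges, and $Y_t$ gains a $2$-handle. The attaching curve runs along the core of the band in $S_+$, across a face, back along the core in $S_-$, and across a second face. It meets the suture once in each face. Sliding the ends of the core down the two edges shows that its arc in $R_+$ is $\tau_i\subset S_+$. Sliding them up shows that its arc in $R_-$ is $\sigma_i\subset S_-$.

In $\Sigma'\cup S^t$, the two new curves follow these arcs and cross once in the new band, at $c_i$. The free sides of the band lie in the right quadrants at $c_i$, which are the outgoing ones. This is the second move.
\end{proof}

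Now cap off the boundary of $\Sigma_S$, putting $z$ and the $w_j$ in the caps. For a generator $\y$, let $\nu(\y)$ be the number of the points $c_i$ that it contains.

\begin{lem}\label{action}
Suppose that for each $j\geq1$ the suture $\mu_j$ contains exactly $a_j$ edges of $S$, all of them left edges. Then $A(\y)=\mathrm{const}-\nu(\y)$.
\end{lem}
\begin{proof}
Let $D=D(\y,\y')$. For $t\notin\{t_1,\dots,t_q\}$, the preimage of the vertical segment at $t$ is a union of arcs which cross no curves. Let $s(t)$ be the sum of the multiplicities of $D$ along them.

The left edges lie on the $\mu_j$, and possibly on $\mu_0$, where the multiplicity is zero. So $s(0)=\area(D)$. All right edges lie on $\mu_0$, so $s(1)=0$. The function $s$ changes only at the $t_i$, where it jumps by $\mathrm{out}_{c_i}(D)-\mathrm{in}_{c_i}(D)$. By (\ref{corner}), the jumps add up to $\nu(\y)-\nu(\y')$. Hence $A(\y)-A(\y')=\nu(\y')-\nu(\y)$.
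\end{proof}

\begin{prop}\label{lowest}
Suppose $Y$ is irreducible, and let $a$ be the least number with $H_*(\CF_{\leq a})\neq0$. Then some non-zero class in $H_*(\CF_{\leq a})$ maps to $c(\xi)\in\HF(-M)$, for a contact structure $\xi$ on $M$.
\end{prop}
\begin{proof}
Rescale the weights so that $\psi$ is an integral class. By Theorem \ref{taut}, $(Y,\gamma)$ is taut. Theorem \ref{groomed} gives a groomed surface $S$ dual to $\psi$ with a taut decomposition, and another dual to $-\psi$.

For either surface, $S\cap R_\pm$ consists of arcs, since $R_\pm$ is connected and $\psi$ is non-zero on the sutures. Moreover $\partial S$ crosses $\mu_j$ exactly $a_j$ times. The edges on $\mu_1,\dots,\mu_n$ are all rising for one sign and all falling for the other, and those on $\mu_0$ have the opposite type. Choose the sign for which the edges on $\mu_1,\dots,\mu_n$ are of the left type. Any closed components of $S$ are null-homologous, since $H_2(Y)=0$. We discard them, and the decomposition remains taut.

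Every boundary circle of $S$ now has edges of both types, so every component of $S$ crosses $\mu_0$. Next to such a crossing, push an arc of $\partial_+S$ towards the positive side of $S$ and across $\mu_0$. This adds one rising and one falling edge on $\mu_0$. The bigon it creates in $R_-$ lies on the negative side of $S$, so the sutures of the decomposed manifold change only by an isotopy. After doing this once for each component, we have ($*$) and the hypothesis of Lemma \ref{action}.

The result $(Y',\gamma')$ of the decomposition is taut, and its surfaces $R_\pm$ have no closed components, so it is balanced. By Theorem \ref{nonzero}, its complex contains a cycle $u$ which represents a non-zero class $EH(\xi')$.

We may compute with the diagram $\Sigma_S$. Cap off $\mu_1,\dots,\mu_n$ but not $\mu_0$. This gives a diagram of $N$ minus a ball, whose complex is $\CF$. We claim that it too is obtained from $\Sigma'$ by the moves of Theorem \ref{handles}.

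The circle $\mu_j$ consists of $a_j$ left edges and $a_j$ arcs of $\partial\Sigma'$. It is therefore already a boundary circle once the strips of Lemma \ref{reglue} have been attached, and we can cap it at that stage. Its cap and its $a_j$ strips form a single disk, attached to $\Sigma'$ along $a_j$ disjoint arcs. Attaching such a disk amounts to attaching $a_j-1$ bands. The $q$ later moves take place along right edges, which do not meet the caps, and so they go through unchanged. This proves the claim.

By Theorem \ref{handles}, the map
\[ \iota(\y)=\y\cup\{c_1,\dots,c_q\} \]
is a chain map from the complex of $\Sigma'$ to $\CF$, and $\iota(u)$ represents $c(\xi)$ for a contact structure $\xi$ on $M$. The map $\iota$ is a bijection onto the span of the generators with $\nu=q$. By Lemma \ref{action}, these are exactly the generators of least action, say $a'$. Thus $\iota$ is an isomorphism of complexes onto $\CF_{\leq a'}$, and $\iota(u)$ is non-zero in $H_*(\CF_{\leq a'})$. There are no generators below $a'$, so $a'=a$.
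\end{proof}

\begin{proof}[Proof of Theorem \ref{forward}]
Choose rational weights, one in each region, for which $\x$ is the unique generator of least action. The subcomplex $\CF_{\leq A(\x)}$ is spanned by $\x$. So $\x$ is a cycle, $a=A(\x)$, and $[\x]$ is the only non-zero class of $H_*(\CF_{\leq a})$. By Lemma \ref{irreducible}, $Y$ is irreducible, and Proposition \ref{lowest} applies.
\end{proof}

\begin{rem}
It matters that $\x$ is a single generator of the diagram. One cannot replace this by the condition that $H_*(\CF_{\leq a})$ has rank one. For example, let $M$ be the Poincar\'e sphere with its non-tight orientation and let the graph be an unknot. The lowest homology has rank one and survives in $\HF(-M)$, but it is not a contact class. Lemma \ref{irreducible} is what excludes such examples.
\end{rem}

\section{A special case}\label{special}

We now turn to diagrams that come from open books. Let $(P,\phi)$ be an open book compatible with $\xi$ on $M$, and choose arcs which cut $P$ into a disk. Honda, Kazez and Mati\'c \cite{hkmclass} build from these a pointed diagram of $-M$ on the union of two pages. On the first page the curves consist of the arcs and their push-offs, and each arc meets its push-off in one point $x_i$. Both outgoing quadrants at $x_i$ belong to the region containing $z$, and $\x=(x_1,\dots,x_g)$ represents $c(\xi)$.

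\begin{thm}\label{converse}
The generator $\x$ of an open book diagram is a ground state.
\end{thm}
\begin{proof}
Suppose that a convex combination $E=\sum_{\y\neq\x}t_\y D(\x,\y)$ is non-negative. Choose a $\y$ with $t_\y>0$, and a point $x_i\notin\y$. By (\ref{corner}),
\[ \mathrm{out}_{x_i}(E)-\mathrm{in}_{x_i}(E)=\sum_{\y'\neq\x}t_{\y'}\,(1-[x_i\in\y'])>0. \]
But $\mathrm{out}_{x_i}(E)=2n_z(E)=0$ and $\mathrm{in}_{x_i}(E)\geq0$, a contradiction. Now apply Lemma \ref{gordan}.
\end{proof}

Every contact structure has a compatible open book \cite{giroux}, so Theorems \ref{forward} and \ref{converse} prove Theorem \ref{main}. If the open book has a sobering arc, then $\xi$ is overtwisted \cite{goodman}, and this ground state is a boundary.

\section{A criterion for non-vanishing}\label{criterion}

\begin{thm}\label{crit}
For a rational homology sphere $M$ the following are equivalent:
\begin{enumerate}
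\item $M$ carries a contact structure with $c(\xi)\neq0$.
\item Some pointed diagram of $-M$ has a ground state which is not a boundary.
\item Some pointed diagram of $-M$ has weighted points for which $Y$ is irreducible and the lowest non-zero group $H_*(\CF_{\leq a})$ injects into $\HF(-M)$.
\end{enumerate}
\end{thm}
\begin{proof}
Theorem \ref{converse} shows that (1) implies (2). Given (2), choose weights making the ground state the unique generator of least action. Then $H_*(\CF_{\leq a})$ is spanned by it and $Y$ is irreducible by Lemma \ref{irreducible}, which gives (3). Proposition \ref{lowest} shows that (3) implies (1).
\end{proof}

The criterion can sometimes be checked by counting, without knowing the differential.

\begin{cor}\label{count}
Suppose a pointed diagram of $-M$ has $k$ generators, of which $\ell$ are ground states. If
\[ 2\ell>k-\dim\HF(M), \]
then $M$ carries a tight contact structure with $c(\xi)\neq0$.
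\end{cor}
\begin{proof}
The boundaries form a subspace of dimension $\frac12(k-\dim\HF(M))$. The ground states are linearly independent, so they cannot all lie in it.
\end{proof}

\section{Strong L-spaces}\label{strong}

The least number of generators in a Heegaard diagram of $M$ is its {\it simultaneous trajectory number} \cite{osprop}. It is at least $\dim\HF(M)$, which in turn is at least $|H_1(M)|$. The strong L-spaces are the manifolds for which all three numbers agree.

\begin{thm}\label{minimal}
If the simultaneous trajectory number of a rational homology sphere $M$ equals $\dim\HF(M)$, then both $M$ and $-M$ carry contact structures with non-zero invariant. In particular both are tight.
\end{thm}
\begin{proof}
Exchanging $\alpha$ and $\beta$ reverses the orientation of the manifold and preserves the number of generators. So $M$ and $-M$ both have diagrams with $k=\dim\HF(M)$. Every diagram has $\ell\geq1$, and Corollary \ref{count} applies.
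\end{proof}

This contains Corollary \ref{strongintro}. Branched double covers of non-split alternating links are strong L-spaces \cite{greene}. Greene and Levine \cite{gl} ask whether there are any others, and the corollary does not depend on the answer. In a diagram with $|H_1(M)|$ generators there is one generator in each $\mathrm{Spin}^c$ structure, which gives more:

\begin{cor}\label{many}
If a diagram of $-M$ has $|H_1(M)|$ generators, of which $\ell$ are ground states, then $M$ carries at least $\ell$ pairwise non-isotopic tight contact structures.
\end{cor}
\begin{proof}
Each ground state is the non-zero invariant of a contact structure. These invariants lie in different $\mathrm{Spin}^c$ structures, so the contact structures are not even homotopic.
\end{proof}

As an example, take the genus one diagram of $\pm L(p,1)$ with $p\geq2$. Its generators $k$ and regions $r_k$ are indexed by $\zz/p$. The region $r_k$ has two opposite corners at $k$, and its other corners are at $k-1$ and $k+1$. Put $z$ in $r_0$. For $k\neq0$ we have $r_k=\pm(D(k-1,k)+D(k+1,k))$, so
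\[ A(k-1)-2A(k)+A(k+1)=\pm\area(r_k), \]
with a sign which depends only on the orientation. Thus $A(0),\dots,A(p)$ is an arbitrary strictly convex sequence with equal ends for one orientation, and a strictly concave one for the other.

In the convex case the ground states are $1,\dots,p-1$. In the concave case the only ground state is $0$. By the classification of Giroux and Honda \cite{girouxlens,honda}, $L(p,1)$ has $p-1$ tight contact structures and $L(p,p-1)$ has one. So here the ground states of a single genus one diagram account for all of them.

The diagrams of Theorem \ref{converse} may have very large genus. The example suggests asking whether that is necessary.

\begin{quest}
Is the invariant of every tight contact structure on a rational homology sphere represented by a ground state in a diagram of minimal genus?
\end{quest}

\end{document}
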